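\documentclass[a4paper]{article}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\cBP}{cBP}
\DeclareMathOperator{\Tv}{Tv}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{Counting colored Birch and Tverberg partitions:\\ sharp and factorial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2012, Hell proved that the number of colored Birch partitions of $k(d+1)$ points in $\R^d$
is zero or at least $2^{k-d-1}$. We determine its least positive value for all $d$ and $k$,
namely $\prod_{i=0}^d\lfloor\frac{k+i}{d+1}\rfloor!$. A factorial lower bound for the number
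of colored Tverberg partitions follows. We also show that any $N+1=(d+1)(r-1)+1$ points have at
least $23^{-N}((r-1)!)^d$ colored Tverberg partitions on average over all colorings. Hence
Sierksma's conjecture holds up to a factor $23^N$, for every $r$. The same method shows that
the constant of the first selection lemma decays only exponentially in $d$.
\end{abstract}

\section{Introduction}\label{sec-intro}
Let $d\geq1$, $r\geq2$, and $N=(d+1)(r-1)$. Tverberg's theorem~\cite{tverberg} from 1966 splits
any $N+1$ points of $\R^d$ into $r$ blocks whose convex hulls share a point. B\'ar\'any \&
Larman~\cite{bl} studied a version in which the points carry colors and every block has to be
\emph{rainbow}, that is, without two points of the same color. Its tight form is due to
Blagojevi\'c, Matschke \& Ziegler.

\begin{thm}[\cite{bmz}]\label{thm-bmz}
Color the vertices of the simplex $\Delta_N$ so that each of the colors $0,\ldots,d$ is used
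$r-1$ times and the color $d+1$ is used once. If $r$ is prime, then for every continuous map
$f:\Delta_N\to\R^d$ there are $r$ pairwise disjoint rainbow faces whose images have a common point.
\end{thm}

We call such colorings \emph{admissible}, whether or not $r$ is prime. A \emph{Tverberg
partition} of $f$ is an unordered partition of the vertex set of $\Delta_N$ into $r$ faces whose
images have a common point. Let $\Tv(f)$ be their number. Given an admissible coloring, let $T(f)$
count the \emph{colored} ones, those with rainbow blocks. An unused vertex can always join a face
that lacks its color, so Theorem~\ref{thm-bmz} says that $T(f)>0$ for prime $r$. For $r=4$ and
$d\geq3$, Sober\'on~\cite{soberon} found affine maps with $T(f)=0$.

Sierksma conjectured that $\Tv(f)\geq((r-1)!)^d$ for affine $f$. This value is attained by a
simplex with $r-1$ points near each vertex and one point in the middle. Lower bounds are due to
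Vu\v{c}i\'c \& \v{Z}ivaljevi\'c~\cite{vz} for primes, to Hell~\cite{hell07} for prime powers, and
to M.~Blagojevi\'c \& P.~Blagojevi\'c~\cite{bb} for all $r\geq3$. They are roughly the square root
of the conjectured number. Hell~\cite{hell08} also proved $\Tv(f)\geq(r-d)!$. For fixed $d$ and
$r\to\infty$, all these bounds are at most $(r!)^{\max\{1,(d-1)/2\}+o(1)}$. For $T(f)$ and $d\geq2$,
the only bounds we know of are those of Hell~\cite{hell14}, which are exponential in $r$.\\

Hell's bounds come from counting partitions around one fixed point. Let $p\in\R^d$, and let $X$
consist of $k(d+1)$ points in $\R^d$, with $k$ points in each of the color classes
$C_0,\ldots,C_d$. A \emph{colored Birch partition of $X$ to $p$} is an unordered partition of $X$
into $k$ rainbow blocks, each containing $p$ in its convex hull. Their number is $\cBP_k(X)$.
Points are labeled and may coincide. They are in \emph{general position} if any $d+1$ of them are
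affinely independent.

Assume that $X\cup\{p\}$ is in general position and $k\geq d+2$. The main theorem of~\cite{hell14}
states that $\cBP_k(X)$ is even, and that a positive value is at least $2^{k-d-1}$. It gives the
better bounds $\lceil\frac k2\rceil!\lfloor\frac k2\rfloor!$ for $d=1$, and $8\cdot3^{k-6}$ for
$d=2$, $k\geq6$. Our first result gives the exact minimum. Put
\begin{gather*}
\beta_d(k)=\prod_{i=0}^d\Big\lfloor\frac{k+i}{d+1}\Big\rfloor!
=\prod_{j=1}^k\Big\lceil\frac{j}{d+1}\Big\rceil\;\geq\;\frac{k!}{(d+1)^k},\\
e_d(k)=\Big\lceil k-(d+1)\log_2\Big(1+\frac{k}{d+1}\Big)\Big\rceil .
\end{gather*}
The expression rounded in $e_d(k)$ is strictly convex in $k$ and vanishes at $0$ and $d+1$. Hence
$e_d(k)$ is positive and non-decreasing for $k\geq d+2$.

\begin{thm}\label{thm-birch}
For all $d,k\geq1$, the number of colored Birch partitions has the following properties.
\begin{enumerate}[\rm (i)]
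\item\label{b-div} If $X\cup\{p\}$ is in general position and $k\geq d+2$, then $2^{e_d(k)}$
divides $\cBP_k(X)$.
\item\label{b-low} For arbitrary $X$: $\;\cBP_k(X)>0\;\Longrightarrow\;\cBP_k(X)\geq\beta_d(k)$.
\item\label{b-ex} For all non-negative integers with $k_0+\dots+k_d=k$ there is a set $X$, with
$X\cup\{p\}$ in general position, such that $\cBP_k(X)=k_0!\cdots k_d!$.
\end{enumerate}
\end{thm}

By (\ref{b-ex}), the bound (\ref{b-low}) is optimal for all $d$ and $k$, and the exponent in
(\ref{b-div}) is optimal whenever $k=(d+1)(2^a-1)$. The numbers $\beta_d(k)$ agree with the minima
that Hell found by computer for $d=2$, $4\leq k\leq9$, and for $d=3$, $5\leq k\leq8$.

Theorem~\ref{thm-birch} turns the exponential bounds for $T(f)$ into a factorial one. An affine map
is \emph{generic} if the coordinates of the images of the vertices are algebraically independent
over $\mathbb Q$.

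\begin{thm}\label{thm-ctv}
Let $r>d$, let $f:\Delta_N\to\R^d$ be affine, and fix an admissible coloring.
\begin{enumerate}[\rm (i)]
\item\label{t-div} If $f$ is generic and $r\geq2d+2$, then $2^{e_d(r-d)}$ divides $T(f)$.
\item\label{t-low} If $r$ is prime, or more generally if $T(f)>0$, then $T(f)\geq\beta_d(r-d)$.
\end{enumerate}
\end{thm}

For fixed $d$ this bound is $(r!)^{1-o(1)}$, while Sierksma's configuration suggests
$(r!)^{d-o(1)}$. We cannot prove the latter for each single coloring. By a different method we
prove it on average, for every $r$.

\begin{thm}\label{thm-avg}
Let $\gamma=4\sqrt2$ if $r$ is a power of two, and $\gamma=16\sqrt2<23$ otherwise. Every affine map
$f:\Delta_N\to\R^d$ has the following properties.
\begin{enumerate}[\rm (i)]
\item\label{a-col} The average of $T(f)$ over all admissible colorings is at least
$\gamma^{-N}((r-1)!)^d$.
\item\label{a-unc} $\displaystyle\Tv(f)\;\geq\;\gamma^{-N}\frac{N!}{(r-1)!\,((d+1)!)^{r-1}}
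\;\geq\;\gamma^{-N}((r-1)!)^d$.
\end{enumerate}
If $r$ is a power of two, both properties hold for all continuous maps.
\end{thm}

By Sierksma's configuration, only the factor $\gamma^{-N}$ in front of $((r-1)!)^d$ can be
improved. In particular, for fixed $d$ the least number of Tverberg partitions is $(r!)^{d-o(1)}$.

The proof has a consequence for B\'ar\'any's first selection lemma~\cite{barany}: any $n$ points in
$\R^d$ span at least $(c_d-o(1))\binom n{d+1}$ simplices with a common point, where $c_d>0$.
Gromov~\cite{gromov} proved $c_d\geq\frac{2d}{(d+1)(d+1)!}$, even for continuous maps. The
refinements in~\cite{mw,kms} remain of order $e^{-\Theta(d\log d)}$. Bukh, Matou\v{s}ek \&
Nivasch~\cite{bmn} showed $c_d\leq(d+1)!/(d+1)^{d+1}=e^{-d+o(d)}$. We obtain $c_d=e^{-\Theta(d)}$.

\begin{cor}\label{cor-sel}
For every continuous map $f:\Delta_{n-1}\to\R^d$, some point lies in the images of at least
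\[\Big((4\sqrt2)^{-(d+1)}-\frac1n\binom{d+1}2\Big)\binom n{d+1}\]
of the $d$-dimensional faces.
\end{cor}

Sections~\ref{sec-birch} and~\ref{sec-ctv} contain the proofs of Theorems~\ref{thm-birch}
and~\ref{thm-ctv}. Section~\ref{sec-avg} proves Theorem~\ref{thm-avg} and Corollary~\ref{cor-sel}.
Section~\ref{sec-rem} discusses what remains open.

\section{Proof of Theorem~\ref{thm-birch}}\label{sec-birch}
We take $p$ to be the origin $o$. As in~\cite{hell14}, the lower bound is derived from evenness,
so we begin with Property~(\ref{b-div}). It rests on the standard fact that a generic ray from $o$
meets the boundary of a simplex an odd number of times exactly if the simplex contains $o$.

Let $X\cup\{o\}$ be in general position, and fix a vector $v$ that is not in the linear span of any
$d-1$ points of $X$. For a rainbow set $B=\{x_0,\ldots,x_d\}$ with $x_i\in C_i$, let $u_i(B)=1$ if
$v\in\cone(B\setminus\{x_i\})$, and $u_i(B)=0$ otherwise. The value $u_i(B)$ does not depend on $x_i$.

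\begin{lem}\label{lem-ray}
The sum $\sum_iu_i(B)$ equals $1$ if $o\in\conv(B)$, and it equals $0$ or $2$ otherwise.
\end{lem}
\begin{proof}
The solutions $\lambda\in\R^{d+1}$ of $\sum\lambda_ix_i=v$ form a line. Its direction is the linear
dependence of $B$, which has no zero entry. By the choice of $v$, at most one coordinate vanishes at
each point of the line. If $o\in\conv(B)$, the dependence has constant sign, and the line meets the
non-negative orthant in a ray. Otherwise it meets the orthant in a proper segment or not at all.
In each case $\sum_iu_i(B)$ counts the endpoints of the intersection.
\end{proof}

\begin{proof}[Proof of Property~(\ref{b-div})]
By Lemma~\ref{lem-ray}, the indicator of $o\in\conv(B)$ equals $u_0(B)+\dots+u_d(B)-2u_*(B)$ for
some $u_*(B)\in\{0,1\}$. Hence
\[\cBP_k(X)=\sum_{\mathcal P}\prod_{B\in\mathcal P}\big(u_0(B)+\dots+u_d(B)-2u_*(B)\big),\]
where $\mathcal P$ runs over all partitions of $X$ into $k$ rainbow blocks. After expanding, the
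terms correspond to such partitions in which every block is marked with one of $0,\ldots,d,*$.

Delete the point of color $i$ from each block marked $i$, for $0\leq i\leq d$, and group the terms
by the marked family that remains. Suppose that $k_i$ blocks are marked $i$, and let
$k'=\sum k_i\leq k$. The $k_i$ deleted points of color $i$ can be put back in $k_i!$ ways. So the
group has $\prod k_i!$ terms. They all have the same value, either $0$ or $(-2)^{k-k'}$.

Let $s(a)\leq\log_2(1+a)$ be the binary digit sum of $a$. By Legendre's formula, the exponent of $2$
in $2^{k-k'}\prod k_i!$ is
\[k-\sum_{i=0}^d s(k_i)\;\geq\;k-\sum_{i=0}^d\log_2(1+k_i)\;\geq\;k-(d+1)\log_2\Big(1+\frac k{d+1}\Big).\]
Thus $2^{e_d(k)}$ divides the contribution of every group.
\end{proof}

\begin{proof}[Proof of Property~(\ref{b-low})]
First let $X\cup\{o\}$ be in general position. Write $C_0=\{x_1,\ldots,x_k\}$, and let
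$\mathcal S_0\neq\emptyset$ be the set of all colored Birch partitions. We single out one of them by
always choosing a rarest block.

Given $\mathcal S_{j-1}$, let $\mathcal A_j$ be the set of blocks that contain $x_j$ and occur in
a member of $\mathcal S_{j-1}$. Put $s_j=|\mathcal A_j|$. Choose $B_j\in\mathcal A_j$ that occurs in
the fewest members of $\mathcal S_{j-1}$, and let $\mathcal S_j$ consist of these members. Then
$1\leq|\mathcal S_j|\leq|\mathcal S_{j-1}|/s_j$, and $\{B_1,\ldots,B_k\}$ is the only member of
$\mathcal S_k$. Therefore
\begin{equation}\label{eq-prod}
\cBP_k(X)\geq s_1s_2\cdots s_k.
\end{equation}

A block $A\in\mathcal A_j\setminus\{B_j\}$ is disjoint from $B_1,\ldots,B_{j-1}$ and is not contained
in $B_j$. So it meets some $B_l$ with $l>j$. For each such $A$ choose one such $l$, and draw an arrow
$j\to l$. At most $s_j-1$ arrows leave $j$. For $j=k,k-1,\ldots,1$ in turn, let $c(j)$ be the least
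positive integer that differs from $c(l)$ for all arrows $j\to l$. Then $c(j)\leq s_j$.

Let $I$ be a non-empty set on which $c$ is constant. We claim that $Y=\bigcup_{j\in I}B_j$ has only
one colored Birch partition. Suppose there were a second one. Together with the blocks $B_j$,
$j\notin I$, it forms a member $\mathcal P$ of $\mathcal S_0$. Let $j$ be the least index for which
the block $A$ of $\mathcal P$ containing $x_j$ is not $B_j$. Then $j\in I$, $A\subset Y$, and
$\mathcal P\in\mathcal S_{j-1}$. So $A\in\mathcal A_j\setminus\{B_j\}$, and the arrow drawn for $A$
joins two elements of $I$. This contradicts the definition of $c$.

Thus $\cBP_{|I|}(Y)=1$ is odd, and Property~(\ref{b-div}) forces $|I|\leq d+1$. So $c$ takes each
value at most $d+1$ times, and the $j$-th smallest of the numbers $c(1),\ldots,c(k)$ is at least
$\lceil j/(d+1)\rceil$. With (\ref{eq-prod}) we get $\cBP_k(X)\geq\prod_jc(j)\geq\beta_d(k)$.

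Now let $X$ be arbitrary, and fix one colored Birch partition. Each of its blocks is a limit of
$d$-simplices with $o$ in their interior. Hence there are sets $X'$ arbitrarily close to $X$, with
$X'\cup\{o\}$ in general position, such that $\cBP_k(X')>0$. The condition $o\in\conv(B)$ is closed.
So for $X'$ close enough, every colored Birch partition of $X'$ is one of $X$.
\end{proof}

\begin{proof}[Proof of Property~(\ref{b-ex})]
Let $a_1,\ldots,a_d$ be the vertices of a simplex in $\R^{d-1}$ with $\sum a_l=0$. For $1\leq j\leq k$
define points in $\R^{d-1}\times\R$ by $z_j=(0,-1)$ and
\[y_{l,j}=(a_l,\;jk^{l-1})\quad(1\leq l<d),\qquad
y_{d,j}=\Big(a_d,\;\frac12-\sum_{l<d}jk^{l-1}\Big).\]
Let $F_j=\{y_{1,j},\ldots,y_{d,j}\}$. Give color $i$ to exactly $k_i$ of the points $z_j$, and give the
points of $F_j$ the $d$ colors that differ from the color of $z_j$.

A set with $o$ in its convex hull contains some $y$-point. Projecting to $\R^{d-1}$ shows that it
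contains a point $y_{l,\cdot}$ for every $l$. So each block of a colored Birch partition has the
form $\{y_{1,j_1},\ldots,y_{d,j_d},z_j\}$. Such a set contains $o$ in its convex hull exactly if
\[h=\frac12+\sum_{l<d}(j_l-j_d)k^{l-1},\]
the sum of the last coordinates of its $y$-points, is positive. In that case $o$ is an interior point.

The values $h$ of the $k$ blocks lie in $\frac12+\mathbb Z$ and add up to $k/2$. If they are all
positive, they all equal $\frac12$. Since $|j_l-j_d|<k$, this means $j_1=\dots=j_d$. Hence the colored
Birch partitions arise exactly by matching each $F_j$ with a $z$-point of its missing color. There are
$\prod k_i!$ ways to do so. The blocks of these partitions contain $o$ in their interior, and avoiding
$o$ is an open condition. So a small perturbation into general position does not change the count.
\end{proof}

\section{Proof of Theorem~\ref{thm-ctv}}\label{sec-ctv}
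We follow the reduction of~\cite{hell14}. We record the usual dimension count in a form that also
serves in Section~\ref{sec-avg}. Call $f$ \emph{PL-generic} if it is affine on the simplices of a
subdivision of $\Delta_N$, and the images of the vertices of the subdivision have algebraically
independent coordinates. These maps are dense among the continuous maps.

\begin{lem}\label{lem-gen}
Let $f$ be generic or PL-generic, and let $B_1,\ldots,B_r$ be the vertex sets of pairwise disjoint
faces whose images have a common point. Then they cover all vertices, and $|B_j|\leq d+1$ for all $j$.
\end{lem}
\begin{proof}
The common point lies in the images of disjoint simplices of the subdivision, the $j$-th of which has
at most $|B_j|$ vertices. Affine subspaces spanned by disjoint sets of algebraically independent points
meet only if their codimensions add up to at most $d$; see e.g.~\cite[Sect.~1]{bb}. Hence
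\[d\geq\sum_j\max\{0,d+1-|B_j|\}\geq\sum_j(d+1-|B_j|)\geq r(d+1)-(N+1)=d.\]
Equality throughout gives both claims.
\end{proof}

Call a block \emph{full} if it has $d+1$ elements. In a partition of the $N+1$ vertices into $r$ blocks
of size at most $d+1$, the numbers $d+1-|B_j|$ add up to $d$. So at least $r-d$ blocks are full.

\begin{proof}[Proof of Theorem~\ref{thm-ctv}]
Let $z$ be the vertex of color $d+1$. Consider $k$ disjoint full rainbow blocks with union $Y$. If
$z\in Y$, its block misses exactly one color $c\leq d$, and we recolor $z$ with $c$. Then $Y$ has $k$
points in each of the colors $0,\ldots,d$. Recoloring does not change which partitions of $Y$ into $k$
full blocks are rainbow. Indeed, for either coloring such a partition is rainbow exactly if each block
has one point of each color in $\{0,\ldots,d\}\setminus\{c\}$.

(\ref{t-low}) Take a colored Tverberg partition with common point $p$. A block of size $d+2$ contains
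$z$, and by Carath\'eodory's theorem one of its vertices $x$ is not needed to cover $p$. Move $x$ to the
block that lacks the color of $x$, or to the block that lacks color $0$ if $x=z$. Now all blocks have
size at most $d+1$. Let $Y$ be the union of $r-d$ full blocks. Every colored Birch partition of $f(Y)$
to $p$, together with the other $d$ blocks, is a colored Tverberg partition.
Theorem~\ref{thm-birch}(\ref{b-low}) yields $T(f)\geq\beta_d(r-d)$.

(\ref{t-div}) By Lemma~\ref{lem-gen} all blocks have size at most $d+1$. Group the colored Tverberg
partitions by their set of non-full blocks, and consider one group. The affine hulls of the images of
these blocks have codimensions adding up to $d$. So they meet in a single point $p$, whose coordinates
are rational functions of the coordinates of these images. Let $Y$ be the set of the remaining vertices.
By genericity, $f(Y)\cup\{p\}$ is in general position. The group has exactly $\cBP_k(f(Y))$ members, for
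some $k\geq r-d\geq d+2$. This number is divisible by $2^{e_d(k)}$, and $e_d(k)\geq e_d(r-d)$.
\end{proof}

\section{Proof of Theorem~\ref{thm-avg}}\label{sec-avg}
Put $m=d+1$, and number the vertices of $\Delta_N$ by $0,\ldots,N$. The key is that an exponentially
small supply of candidates is enough for Tverberg's theorem.

\begin{prop}\label{prop-fam}
There is a family $\F$ of at most $\gamma^N$ partitions of $\{0,\ldots,N\}$ into $r$ blocks of size at
most $d+1$, depending only on $d$ and $r$, that contains a Tverberg partition of every affine map
$\Delta_N\to\R^d$. If $r$ is a power of two, it contains one of every continuous map.
\end{prop}

Several ideas in this section have predecessors. Counting by means of a small invariant part of the
configuration space goes back to Vu\v{c}i\'c \& \v{Z}ivaljevi\'c~\cite{vz}, who used joins of circles.
We use a product of spheres, which encode sign patterns on an interval as in Hobby \& Rice~\cite{hr}.
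The resulting walks on a cube resemble the binary necklace splittings of Asada et al.~\cite{asada} and
Joji\'c, Panina \& \v{Z}ivaljevi\'c~\cite{jpz}. For general $r$ we combine a group action having several
orbits with the affine structure, a strategy used in~\cite{bb}. Generic offsets as in Step~2 below appear
in work of Meunier et al.~\cite{mmss} on the colorful Carath\'eodory theorem.

For $U=0$, the next lemma is a special case of the Borsuk--Ulam theorems of Fadell \&
Husseini~\cite{fh} and Ramos~\cite{ramos}.

\begin{lem}\label{lem-bu}
Let $K$ be the unit ball of a Euclidean space $U$, and let $M=S^{\nu_1}\times\dots\times S^{\nu_s}$.
Let $\Phi_0:K\times M\to U$ and $\Phi_a:K\times M\to\R^{\nu_a}$, $1\leq a\leq s$, be continuous maps in
the variables $(u,z_1,\ldots,z_s)$. Assume the following.
\begin{enumerate}[\rm (i)]
\item $\Phi_0$ is even in each $z_a$, and $\langle\Phi_0(u,z),u\rangle>0$ whenever $|u|=1$.
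\item For $a\geq1$, each coordinate of $\Phi_a$ is odd in $z_a$, even in $z_{a'}$ for $a'>a$, and even
or odd in each $z_{a'}$ with $a'<a$.
\end{enumerate}
Then $\Phi_0,\ldots,\Phi_s$ have a common zero.
\end{lem}
\begin{proof}
Let $U=0$. The maps define a section of a sum of line bundles over $\prod_a\R P^{\nu_a}$, whose mod~$2$
cohomology ring is $\mathbb F_2[\xi_1,\ldots,\xi_s]/(\xi_1^{\nu_1+1},\ldots,\xi_s^{\nu_s+1})$. The top
Stiefel--Whitney class is a product that has, for each $a$, exactly $\nu_a$ factors of the form $\xi_a$
plus a sum of classes $\xi_{a'}$ with $a'<a$. Multiplying in the order $a=1,\ldots,s$ gives
$\prod_a\xi_a^{\nu_a}\neq0$. So the section has a zero.

Let $U\neq0$. For $|u|=1$ and $0\leq\tau\leq1$, extend the maps to the point $(1+\tau)u$ by
$(1-\tau)\Phi_0(u,z)+\tau u$ and $(1-\tau)\Phi_a(u,z)$. This creates no common zero, and for $\tau=1$ the
value is $(u,0,\ldots,0)$. View the ball of radius $2$ as the upper hemisphere of $S^{\dim U}$. Extend
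$\Phi_0$ oddly and the other $\Phi_a$ evenly to the whole sphere. The first case, with $S^{\dim U}$ as
an additional first factor, gives a common zero, and by symmetry there is one in the upper hemisphere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-fam}]
Write $r=r_1+\dots+r_b$ with $r_i=2^{t_i}$ and $t_1>\dots>t_b\geq0$. We label the $r$ blocks by the pairs
$(i,g)$, where $1\leq i\leq b$ and $g\in\{\pm1\}^{t_i}$. We call $i$ the \emph{group} and $g$ the
\emph{sign vector}. Put
\[N_i=m(r_i-1)=\sum_{l=1}^{t_i}m2^{l-1},\qquad D=m(b-1),\qquad\text{so that } N=D+\sum_iN_i.\]

\noindent{\bf Step 1: The family.} Given a labeling of the vertices, list the sign vectors of the
vertices of group $i$ in increasing order of the vertices. Call the labeling \emph{tame} if every label
is used at least once and at most $m$ times, and each of the $b$ lists satisfies:
\begin{itemize}
\item[(W)] Consecutive sign vectors differ in at most one coordinate, and coordinate $l$ changes at most
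$m2^{l-1}$ times along the list.
\end{itemize}
Let $\F$ be the set of partitions given by tame labelings. To bound $|\F|$, we may assume that every list
starts with $(1,\ldots,1)$.

Suppose that group $i$ has $n_i$ vertices. Give weight $\frac14$ to a step of its list that changes
nothing. For $1\leq h\leq t_i$, give weight $\min\{\frac14,2^{-h}\}$ to a step that changes coordinate
$t_i+1-h$. These weights add up to at most $1$. Hence the products of the weights, summed over all lists
of length $n_i$, give at most $1$. Coordinate $t_i+1-h$ changes at most $m2^{t_i-h}$ times, and
$\sum_{h=3}^{t_i}(h-2)2^{t_i-h}\leq(r_i-1)/2$. So each product is at least $4^{-(n_i-1)}2^{-N_i/2}$.
Once the groups are fixed, there are therefore at most $4^{N+1-b}\,2^{N/2}$ choices for all lists together.
For $b=1$ this gives $|\F|\leq(4\sqrt2)^N$.

For $b\geq2$ we also count the assignments of vertices to groups. Give group $i$ the weight $2^{-i}$.
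We have $n_i\leq mr_i$ and
\[\sum_i(i-1)r_i=\sum_{i<b}(r_{i+1}+\dots+r_b)\leq\sum_{i<b}(r_i-1)\leq r-1.\]
Hence $\sum_iin_i\leq(N+1)+m(r-1)=2N+1$. By the same argument as before there are at most $2^{2N+1}$
assignments. Thus $|\F|\leq2^{2N+1}\,4^{N-1}\,2^{N/2}\leq(16\sqrt2)^N$.\\

Having a given Tverberg partition is preserved under uniform limits of maps, and $\F$ is finite. So we may
assume that $f$ is generic, or that $b=1$ and $f$ is PL-generic. Write $\hat f=(f,1):\Delta_N\to\R^m$, and
fix $\varepsilon>0$.\\

\noindent{\bf Step 2: Assigning groups.} Let $U=\{(u_1,\ldots,u_b)\in(\R^m)^b:\sum u_i=0\}$, which has
dimension $D$, and let $K$ be its unit ball. We define continuous functions $\lambda_{x,i}:K\to[0,1]$ for
all vertices $x$ and groups $i$. For $b=1$ put $\lambda_{x,1}=1$.

For $b\geq2$, choose offsets $c_{x,i}\in[-\varepsilon,\varepsilon]$. Call
$\langle u_i,\hat f(x)\rangle+c_{x,i}$ the \emph{score} of $i$ at $x$, and let $\delta_x(u)$ be the largest
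score at $x$ minus the second largest. Ties between given pairs of groups at $D+1$ given vertices are $D+1$
linear equations in $u\in U$. They are solvable only if the offsets lie in a proper subspace. So we can
choose the offsets such that, for every $u$, at most $D$ vertices have $\delta_x(u)=0$. By compactness there
is an $\eta>0$ such that, for every $u\in K$, at most $D$ vertices have $\delta_x(u)<\eta$. Put
$\lambda_{x,i}=\min\{1,\delta_x/\eta\}$ if $i$ has the largest score at $x$, and $\lambda_{x,i}=0$ otherwise.

In both cases, each $x$ has $\lambda_{x,i}>0$ for at most one $i$. The sums $\Lambda_i=\sum_x\lambda_{x,i}$
satisfy $\sum_i\Lambda_i\geq N+1-D$. So the numbers $E_i=\max\{0,\Lambda_i-N_i\}$ satisfy
\begin{equation}\label{eq-excess}
\sum_iE_i\geq1.
\end{equation}
For $b\geq2$, the relation $\sum u_i=0$ shows that the largest score at any $x$ is at least $-\varepsilon$.
Therefore
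\begin{equation}\label{eq-pos}
\lambda_{x,i}(u)>0\;\Longrightarrow\;\langle u_i,\hat f(x)\rangle\geq-2\varepsilon .
\end{equation}

\noindent{\bf Step 3: Assigning sign vectors.} A point $(\zeta_0,\ldots,\zeta_\nu)\in S^\nu$ divides
$[0,1]$ by $\nu$ \emph{cuts} into consecutive intervals of lengths $\zeta_0^2,\ldots,\zeta_\nu^2$. We give
these intervals the signs of $\zeta_0,\ldots,\zeta_\nu$. Cuts are always counted with multiplicity. The
antipodal point has the same cuts and the opposite signs.

Let $M$ be the product of the spheres $S^{m2^{l-1}}$ over all pairs $(i,l)$ with $1\leq l\leq t_i$, in
lexicographic order, and denote its points by $z=(z_{i,l})$. The points $z_{i,1},\ldots,z_{i,t_i}$ give
$N_i$ cuts in total, the cuts of group $i$. Every $\tau\in(0,1)$ other than these cuts receives a sign
vector $g_i(\tau)\in\{\pm1\}^{t_i}$. For such $\tau$ put
\[\psi_i(\tau)=E_i\tau+\#\{\text{cuts of group $i$ that are smaller than }\tau\}.\]
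If $E_i>0$, then $\psi_i$ is strictly increasing with values in $[0,\Lambda_i]$. It opens a gap of length
one at each cut. Divide $[0,\Lambda_i]$ into consecutive closed intervals $J_{0,i},\ldots,J_{N,i}$ of lengths
$\lambda_{0,i},\ldots,\lambda_{N,i}$. With $|\cdot|$ denoting Lebesgue measure, define
\[w_{x,(i,g)}(u,z)=\frac{E_i}{E_1+\dots+E_b}\,\big|\{\tau:\;g_i(\tau)=g,\ \psi_i(\tau)\in J_{x,i}\}\big|.\]
The denominator is positive by (\ref{eq-excess}), and the weights $w_{x,(i,g)}$ add up to $1$. They are
continuous on $K\times M$. At points with $E_i=0$ this follows from the factor $E_i$. At points with $E_i>0$,
the condition on $\tau$ is locally constant in $(u,z)$ for all but finitely many $\tau$, and dominated
convergence applies. The weights have two further properties.
\begin{enumerate}[(a)]
\item \emph{Each vertex has positive weight for at most one label.} A positive weight $w_{x,(i,g)}$ requires
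$\lambda_{x,i}>0$, which determines $i$. Two points with different sign vectors are separated by a cut, so
their images under $\psi_i$ are more than $1$ apart. They cannot both lie in $J_{x,i}$.
\item \emph{If each vertex has positive weight for some label, then this labeling satisfies} (W). For each
vertex $x$ of group $i$ choose $\tau_x$ with $\psi_i(\tau_x)$ in the interior of $J_{x,i}$. Then $g_i(\tau_x)$
is the sign vector of $x$, and $\tau_x$ increases with $x$. Let $x<x'$ be consecutive in group $i$. All
vertices $y$ between them have $\lambda_{y,i}=0$, so $J_{x,i}$ and $J_{x',i}$ are adjacent. Hence
$\psi_i(\tau_{x'})-\psi_i(\tau_x)<2$, and at most one cut lies between $\tau_x$ and $\tau_{x'}$. A change of
coordinate $l$ requires this cut to be one of the $m2^{l-1}$ cuts of $z_{i,l}$.
\end{enumerate}

\noindent{\bf Step 4: The test map.} For a label $j$ let $\omega_j=\sum_xw_{x,j}$. If $\omega_j>0$, let
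$q_j\in\Delta_N$ be the point with barycentric coordinates $w_{x,j}/\omega_j$, and put
$S_j=\omega_j\hat f(q_j)$. If $\omega_j=0$, put $S_j=0$. The vectors $S_j\in\R^m$ depend continuously on the
weights. Define
\[\Phi_{i,l}=\Big(\sum_{g\in\{\pm1\}^{t_i}}\Big(\prod_{a\in A}g_a\Big)S_{(i,g)}\Big)_{A}\in\R^{m2^{l-1}},\]
where $A$ runs over the subsets of $\{1,\ldots,l\}$ that contain $l$. Replacing $z_{i,a}$ by $-z_{i,a}$
permutes the vectors $S_{(i,g)}$ by reversing $g_a$, and it fixes those of the other groups. So the component
with index $A$ is odd in $z_{i,a}$ for $a\in A$, and even in all other sphere variables.

Let $\bar S_i=r_i^{-1}\sum_gS_{(i,g)}$, and let $P$ be the orthogonal projection of $(\R^m)^b$ onto $U$. Put
\[\Phi_0=P(\bar S_1,\ldots,\bar S_b)+3\varepsilon u.\]
This map is even in all sphere variables. If $U\neq0$, then $f$ is affine, so that
$S_j=\sum_xw_{x,j}\hat f(x)$. For $|u|=1$, (\ref{eq-pos}) gives
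\[\langle\Phi_0,u\rangle=3\varepsilon+\sum_{x,i,g}r_i^{-1}w_{x,(i,g)}\langle u_i,\hat f(x)\rangle
\geq\varepsilon>0.\]
By Lemma~\ref{lem-bu}, the map $\Phi_0$ and all $\Phi_{i,l}$ have a common zero. There all non-trivial Fourier
coefficients of the functions $g\mapsto S_{(i,g)}$ vanish. Hence
\begin{equation}\label{eq-zero}
S_{(i,g)}=\bar S_i\ \text{ for all }(i,g),\qquad |P(\bar S_1,\ldots,\bar S_b)|\leq3\varepsilon .
\end{equation}

\noindent{\bf Step 5: The limit.} Let $\varepsilon\to0$ along a sequence for which the weights at these zeros
converge, say to $w^*$. The limit weights add up to $1$ and satisfy (a). The kernel of $P$ is the diagonal, so
by (\ref{eq-zero}) the $r$ vectors $S_j$ belonging to $w^*$ are equal. Their last coordinates give
$\omega_j=1/r$, and then the points $f(q_j)$ coincide. Thus the sets $B_j=\{x:w^*_{x,j}>0\}$ span disjoint
faces whose images have a common point. By Lemma~\ref{lem-gen} they cover all vertices and have size at most $m$.

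For small $\varepsilon$ in our sequence, the weights at the zero are positive wherever $w^*$ is positive. By (a)
they define the same labeling, and by (b) this labeling is tame. So the Tverberg partition formed by the $B_j$
lies in $\F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-avg}]
Let $\mathcal T$ be the set of Tverberg partitions of $f$ with all blocks of size at most $m$. For
$\mathcal P\in\mathcal T$ put $\mathcal P!=\prod_{B\in\mathcal P}|B|!$. Let $\pi$ be a permutation of the
vertices. Proposition~\ref{prop-fam}, applied to $f\circ\pi$, gives some $\mathcal Q\in\F$ with
$\pi(\mathcal Q)\in\mathcal T$. For given $\mathcal Q$ and $\mathcal P$, at most $r!\,\mathcal P!$ permutations
map $\mathcal Q$ to $\mathcal P$. Therefore
\begin{equation}\label{eq-count}
\sum_{\mathcal P\in\mathcal T}\mathcal P!\;\geq\;\frac{(N+1)!}{r!\,\gamma^N}.
\end{equation}

(\ref{a-col}) Each $\mathcal P\in\mathcal T$ is rainbow for at least $r\,\mathcal P!$ admissible colorings.
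To see this, choose in one of $r$ ways the block that receives color $d+1$. A block $B$ has to omit $m-|B|$ of
the colors $0,\ldots,d$, and the chosen block one more. These numbers add up to $m$, so we can let every color be
omitted exactly once. This fixes the color set of each block, and the colors can be distributed within the blocks
in $\mathcal P!$ ways. There are $(N+1)!/((r-1)!)^m$ admissible colorings. By (\ref{eq-count}), the average of
$T(f)$ is at least
\[\frac{((r-1)!)^m}{(N+1)!}\cdot r\cdot\frac{(N+1)!}{r!\,\gamma^N}=\gamma^{-N}((r-1)!)^d.\]

(\ref{a-unc}) The block sizes are at most $m$ and add up to $m(r-1)+1$. Since the factorial is log-convex,
$\mathcal P!\leq(m!)^{r-1}$. Now (\ref{eq-count}) and $N+1\geq r$ give the first inequality. The second one is
$N!\geq(m!)^{r-1}((r-1)!)^m$. It holds because the row-preserving and the column-preserving permutations of an
$m\times(r-1)$ array form two subgroups with trivial intersection.
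\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-sel}]
For $p\in\R^d$, let $\rho(p)$ be the probability that $p$ lies in the image of the face spanned by $d+1$
independent uniformly random vertices of $\Delta_{n-1}$. Call two points equivalent if they lie in the images of
the same faces. There is a finite number $L$ of classes. Let $\rho$ be the maximum of $\rho(p)$.

Let $r>d$ be a power of two. Choose $N+1$ independent uniformly random vertices of $\Delta_{n-1}$. They define a
simplicial map $\Delta_N\to\Delta_{n-1}$, and its composition with $f$ has a Tverberg partition in $\F$. Every
member of $\F$ has at least $r-d$ full blocks. So a given member has a common point in a given class with
probability at most $\rho^{r-d}$. Hence
\[1\leq L\,(4\sqrt2)^{(d+1)(r-1)}\rho^{\,r-d}.\]
As $L$ does not depend on $r$, letting $r\to\infty$ gives $\rho\geq(4\sqrt2)^{-(d+1)}$. Finally, $d+1$ random
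vertices contain a repetition with probability at most $\binom{d+1}2/n$. Conditioned on being distinct, they span
a uniformly random $d$-face.
\end{proof}

\section{Remarks}\label{sec-rem}
The table compares the lower bounds for $T(f)$ in the plane for some primes $r$. For $d\geq3$,
Theorem~\ref{thm-ctv} is strictly stronger than the bound $2^{r-2d-1}$ of~\cite{hell14} as soon as $r\geq3d+3$.
\begin{center}
\begin{tabular}{|c|r|r|}
\hline
$r$ & Bound $8\cdot3^{r-8}$ of~\cite{hell14} & Bound of Theorem~\ref{thm-ctv}\\\hline
11 & 216 & 216\\\hline
13 & 1\,944 & 3\,456\\\hline
17 & 157\,464 & 1\,728\,000\\\hline
19 & 1\,417\,176 & 62\,208\,000\\\hline
23 & 114\,791\,256 & 128\,024\,064\,000\\\hline
\end{tabular}
\end{center}

Theorem~\ref{thm-birch} settles the minimum for colored Birch partitions. Two questions on Tverberg partitions
remain open.

First, let $d\geq2$ be fixed and $r$ prime. Our results place the minimum of $T(f)$ over all affine maps and
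admissible colorings between $(r!)^{1-o(1)}$ and $((r-1)!)^d$. We expect the order $(r!)^{d-o(1)}$. By
Theorem~\ref{thm-birch}(\ref{b-ex}), a better general estimate for colored Birch partitions is not available, so
a proof would have to select the common point with more care. For arbitrary $r$ the average in
Theorem~\ref{thm-avg}(\ref{a-col}) cannot be replaced by the minimum, because of the examples in~\cite{soberon}.

Second, Theorem~\ref{thm-avg} does not prove Sierksma's conjecture, since the factor $\gamma^{-N}$ remains. We have
not optimized $\gamma$, and for small $r$ the bounds of~\cite{vz,hell08,bb} can be better than ours. Any reduction of
the constant $4\sqrt2$ in Proposition~\ref{prop-fam} would carry over to Corollary~\ref{cor-sel}.

\end{document}
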